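\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\fq}{\mathfrak q}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bM}{\mathbf M}
\newcommand{\bK}{\mathbf K}
\newcommand{\bC}{\mathbf C}
\newcommand{\bT}{\mathbf T}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\rk}{rank}

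\begin{document}
\title{\bf $2$-blocks with an abelian hyperfocal subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a $2$-block of a finite group $G$ with an abelian hyperfocal subgroup $Q$ is derived equivalent to its Brauer correspondent in $N_G(Q)$. This is the derived form of Rouquier's conjecture at the prime $2$, with no condition on the defect group. In particular, Brou\'e's abelian defect group conjecture holds for all $2$-blocks. The proof uses the classification of finite simple groups.
\end{abstract}

\section{Introduction}

Fix a prime $p$ and a $p$-modular system $(\cK,\cO,k)$ with $k$ algebraically closed. As usual, $\cK$ is taken large enough for all the finite groups that occur. Let $b$ be a block of a finite group $G$ over $\cO$, let $(P,e_P)$ be a maximal $b$-Brauer pair, and let $\cF$ be its fusion system. For $U\le P$, write $(U,e_U)$ for the Brauer pair below $(P,e_P)$. Puig's hyperfocal subgroup \cite{P00} is
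\[
Q=\langle\,[U,O^p(\Aut_\cF(U))]\mid U\le P\,\rangle .
\]
Let $c$ be the Brauer correspondent of $b$ in $N_G(Q)$. If $Q$ is abelian, Rouquier's conjecture \cite[A.2]{R01} predicts a basic Rickard equivalence between $b$ and $c$. For abelian $P$ it implies Brou\'e's conjecture \cite{B90}.

The first results on this conjecture concerned the numbers $k(b)$ and $l(b)$ of irreducible ordinary and Brauer characters. Watanabe \cite{W14} showed that they agree with $k(c)$ and $l(c)$ when $Q$ is cyclic. Hu and Zhou \cite{HZ} did so for $Q=\mathbb Z_{2^n}\times\mathbb Z_{2^n}$ under centrality assumptions, and with $n\le 2$ in the non-controlled case. A proof of the numerical blockwise weight conjecture has since been announced \cite{OAI}; we do not use it.

Less is known about the algebras. Hu, Zhang and Zhou \cite{HZZ} determined the hyperfocal subalgebra when $Q$ is a Klein four group, and deduced Brou\'e's conjecture when in addition $P$ is abelian. Other known cases of Brou\'e's conjecture for $p=2$ include principal blocks \cite{CR}, defect groups without a direct factor of order $2$ \cite{ZZ}, and inertial quotients of prime order \cite{QZ}. These build on the work of Okuyama \cite{O00} or of Eaton, Kessar, K\"ulshammer and Sambale \cite{EKKS}. Our main result covers all $2$-blocks to which Rouquier's conjecture applies.

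\begin{thm}\label{MT}
Assume that $p=2$ and that $Q$ is abelian. Then the algebras $\cO Gb$ and $\cO N_G(Q)c$ are derived equivalent.
\end{thm}

\begin{rmk}\rm
As the algebras are symmetric, the equivalence can be realised by a Rickard complex. We do not prove that this complex can be chosen \emph{basic}, so that part of Rouquier's prediction is not settled here. Morita equivalence fails already for the principal blocks of $A_5$ and $S_5$. The derived length of $P$ is unbounded, as is shown by $\SL_2(2^a)\wr R$ with $R$ any $2$-group.
\end{rmk}

The proof has two main ingredients. The first is a list of the blocks of components of $G$ that can lie under $b$ (Proposition \ref{class}). A difficulty here is that the fusion system of a covered block need not be contained in $\cF$. The second is a congruence for determinants, which makes certain tilting complexes equivariant under $2$-groups of automorphisms (Proposition \ref{det}). This is what allows non-abelian defect groups.

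Several tools are borrowed. The initial reduction is the usual one, as in \cite{EKKS}. Lemma \ref{pair} uses Dade's Clifford extensions \cite{D73}. Section 4 uses Marcus's graded method \cite{M96}, with a compatibility condition modelled on Sp\"ath's \cite{S13}. Lemma \ref{heis} is a form of the duality for crossed products with abelian groups.

From now on $p=2$ and the hyperfocal subgroup $Q$ of $b$ is abelian. We write $V_4$ for the Klein four group, and refer to \cite{L18} for standard block theory.

\section{Fusion in the blocks covered by $b$}

By \cite[Theorem 2]{W14}, $Q$ is normal in $\cF$. The subsystem $O^2(\cF)$ is saturated over the abelian group $Q$. Hence $E=O^2(\Aut_\cF(Q))$ has odd order, $Q=[Q,E]$ and $C_Q(E)=1$. For $U\le P$, the group $O^2(\Aut_\cF(U))$ is trivial on $U/(U\cap Q)$ and acts on $U\cap Q$ through a subgroup of $E$. So $\Aut_\cF(U)$ is solvable.

For arbitrary blocks, the hyperfocal subgroup is unchanged on passing to a normal subgroup of $2$-power index, and is replaced by its image on passing to a central quotient. For a principal block it is $P\cap O^2(G)$.

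We call $e_Q$, viewed as a block of $N_G(Q,e_Q)$, the \emph{local block} of $b$. It is the Fong--Reynolds correspondent of $c$.

\begin{lem}\label{basic}
The hypothesis and the conclusion of Theorem \ref{MT} are invariant under basic Morita equivalence.
\end{lem}

\begin{proof}
Such an equivalence preserves the fusion system \cite{P99}. The block $e_Q$ of $C_G(Q)$ is nilpotent \cite[4.2]{P00}, so $N_G(Q,e_Q)$ is the stabiliser of a local point of $Q$. By \cite{PZ}, the two local blocks are therefore basically Morita equivalent over $k$. This equivalence lifts to $\cO$ by \cite[Theorem 1.13]{KL}.
\end{proof}

Besides the Fong--Reynolds correspondence, we use the following basic Morita equivalence from \cite{KP}.

\medskip\noindent{\bf (KP)} \emph{Suppose that $b$ covers a $G$-stable nilpotent block of $N\trianglelefteq G$ with defect group $S$. Then $b$ is basically Morita equivalent to a block of a group which, modulo a central subgroup of odd order, has a normal subgroup $S$ with quotient $G/N$.}
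\medskip

Recall that $b$ is quasi-primitive if it covers a single block of each normal subgroup. Let $L$ be a normal subgroup of $G$, or let $b$ be quasi-primitive and $L$ a component of $G$. Put $P_L=P\cap L$ and choose a block $f_{P_L}$ of $C_L(P_L)$ with $e_{P_L}f_{P_L}\ne0$. Then $(P_L,f_{P_L})$ is a maximal Brauer pair of a block $d$ of $L$ under $b$. We write $(U,f_U)$ for the pairs below it, $\cF_L$ for its fusion system and $Q_L$ for its hyperfocal subgroup. Applying Brauer homomorphisms along a subnormal series gives $e_Uf_U\ne0$ for all $U\le P_L$. If $U\not\le Z(L)$, then $C_G(U)$ normalises $L$.

\begin{lem}\label{pair}
Let $U\le P_L$ with $U\not\le Z(L)$, and let $x\in N_L(U,f_U)$. Then $x$ stabilises $e_U$ in each of the following cases.

\noindent{\bf (i)} The block $d$ is principal.

\noindent{\bf (ii)} The image of $C_{\Aut(L)}(U)$ in $\Out(L)$ is a $2$-group.

\noindent{\bf (iii)} We have $x=x_1^{-1}y(x_1)$, where $x_1\in N_L(U,f_U)$ and $y\in\Aut(L)$ stabilises $(U,f_U)$ and has its class in $O_2(\Out(L))$.

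In particular, $\cF_L\subseteq\cF$ if $d$ is principal or $\Out(L)$ is a $2$-group.
\end{lem}

\begin{proof}
Put $f=f_U$ and $B=kC_L(U)f$. Let $\Sigma$ be the group of automorphisms of $L$ which centralise $U$, fix $f$, and are inner on $B$. Suppose that $\sigma\in\Sigma$ acts as conjugation by $a\in B^\times$. In $k[L\rtimes\Aut(L)]$, conjugation by $x$ multiplies $a^{-1}\sigma$ by a unit of $Z(B)$. Let $\langle x,\sigma\rangle\in k^\times$ be the residue of this unit. The pairing is bimultiplicative and is invariant under automorphisms stabilising $(U,f)$. It is trivial when $\sigma\in\Inn(L)$, since $\sigma$ is then induced by an element of $C_L(U)$.

We claim that $\langle x,\Sigma\rangle=1$. In (i), apply the augmentation. In (ii), use that $k^\times$ has no $2$-torsion. In (iii), we have $\langle x,\sigma\rangle=\langle x_1,\sigma^{-1}y^{-1}\sigma y\rangle$, and the commutator is a $2$-element modulo $\Inn(L)$.

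Let $C$ be the stabiliser of $f$ in $C_G(U)$. The blocks of $C_G(U)$ covering $f$ correspond to the blocks of $kCf$, and these lie in the centraliser of $B$ in $kCf$. This centraliser is graded by $C/C_L(U)$, with local identity component. Its homogeneous non-units span a nilpotent ideal. By the claim, $x$ acts trivially modulo this ideal. So $x$ fixes every central idempotent of $kCf$, and hence fixes $e_U$. The last assertion follows from Alperin's fusion theorem.
\end{proof}

Let $\beta$ be any block. Call a subgroup $U$ of its defect group \emph{full} if $U\cong V_4$ or $Q_8$ and every automorphism of $U$ belongs to the fusion system. Let $\fq(\beta)$ be the subgroup generated by the full subgroups. It is contained in the hyperfocal subgroup of $\beta$.

\begin{lem}\label{full}
Let $L$ be a component as above. Suppose that $L\trianglelefteq\tilde L$, that $\tilde L/L$ is abelian, and that the $2$-elements of $\tilde L$ induce elements of $O_2(\Out(L))$. Let $\tilde d$ be a block of $\tilde L$ covering $d$, with a maximal Brauer pair lying over $(P_L,f_{P_L})$. Then $\fq(\tilde d)\le Q\cap Q_L$. In particular, $\fq(\tilde d)$ is abelian.
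\end{lem}

\begin{proof}
A full subgroup $U$ lies in $[\tilde L,\tilde L]\le L$. The blocks of $C_L(U)$ under a given block of $C_{\tilde L}(U)$ are $C_{\tilde L}(U)$-conjugate. Hence $N_{\tilde L}(U,f_U)$ induces all of $\Aut(U)$. In this group choose an element $x_0$ and a $2$-element $y$ whose images in $\Out(U)\cong S_3$ have orders $3$ and $2$. Then $x_1=[x_0,y]$ lies in $L$, and $x=x_1^{-1}yx_1y^{-1}$ has order $3$ in $\Out(U)$. By Lemma \ref{pair}(iii), $x$ stabilises $e_U$ as well as $f_U$. Its odd part $x'$ satisfies $U=[U,x']$, so $U\le Q\cap Q_L$.
\end{proof}

\section{The blocks of the components of $G$}

Let $\bG$ be a simple simply connected algebraic group over $\overline{\mathbb F}_q$ with $q$ odd, and let $F$ be a Frobenius map for an $\mathbb F_q$-structure. Let $\bG\le\tilde\bG$ be the standard regular embedding. Types $A$, $B$, $C$, $D$ are called classical, and this includes ${}^3D_4$. The other types are called exceptional.

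Let $\bH\le\tilde\bG$ be $F$-stable, connected reductive and of maximal rank. Each block of $\bH^F$ is labelled by a semisimple element $s\in\bH^{*F}$ of odd order, and contains a character in the Lusztig series of $s$ \cite[Theorem 9.12]{CE}. The block is \emph{isolated} if $C^\circ_{\bH^*}(s)$ lies in no proper Levi subgroup. We use the following results.

\medskip\noindent{\bf (L1)} \emph{Suppose that $Z(\bH)/Z^\circ(\bH)$ is a $2$-group, so that $C_{\bH^*}(s)$ is connected. Let $\bM\le\bH$ be dual to the smallest Levi subgroup containing $C_{\bH^*}(s)$. Each block of $\bH^F$ labelled by $s$ shares a defect group, and the fusion system on it, with an isolated block of $\bM^F$ labelled by $s$} \cite[Theorem 7.7]{BDR}, \cite[\S19]{P99}.

\smallskip\noindent{\bf (L2)} \emph{In classical type, isolated elements of odd order are central, and the principal block is the only unipotent block} \cite[Theorem 21.14]{CE}, \cite{DM}.

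\begin{lem}\label{classical}
Suppose that $\bH$ is a Levi subgroup of $\tilde\bG$, or that $\bG$ is exceptional. Let $\gamma$ be an isolated block of $\bH^F$. Suppose that $\bH$ has an $F$-orbit of $a$ classical components, with highest roots $\alpha_1,\dots,\alpha_a$. Then $\fq(\gamma)$ contains a Sylow $2$-subgroup of a subgroup $K\cong\SL_2(q^a)$ or $\PSL_2(q^a)$. If $a$ is odd, then $K\cong\SL_2(q^a)$, and its central involution $\prod_i\alpha_i^\vee(-1)$ is non-central in $\bH$ unless the components have type $A_1$.
\end{lem}

In particular $\fq(\gamma)$ is non-abelian. If a component has rank at least $2$, it stays non-abelian modulo $Z(\bH)$.

\begin{proof}
Take roots with respect to a maximally split torus $\bT$ of $\bH$. Let $X$ be its character group and $\Phi$ the root system of $\tilde\bG$. Let $K$ be the image of $\SL_2(q^a)$ in the group generated by the root subgroups for the $\pm\alpha_i$.

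Suppose that $a$ is odd. Then
\[
\textstyle\sum_i\alpha_i\notin2\mathbb Z\Phi,\qquad \sum_i\alpha_i^\vee\notin2\mathbb Z\Phi^\vee .
\]
For a Levi subgroup this holds because the summands are primitive and involve disjoint sets of simple roots or coroots. For exceptional $\bG$, scale the short roots to have squared length $2$. Squared lengths in $2\mathbb Z\Phi$ are then divisible by $8$, whereas $\sum\alpha_i$ has squared length $2a$, $4a$ or $6a$. The same argument applies to coroots.

As $\bG$ is simply connected, it follows that $K\cong\SL_2(q^a)$. In a component of rank at least $2$, some root pairs to $1$ with the coroot of the highest root. This gives the last assertion.

As $Z(\tilde\bG)$ is connected, we also have $\sum\alpha_i\notin2X$. Since $(q^a-1)\alpha_1=(F-1)\sum_{i<a}F^i\alpha_1$, we get $\frac12(q^a-1)\alpha_1\notin(F-1)X$. So $\alpha_1(\bT^F)$ contains a non-square of $\mathbb F_{q^a}$, and some $2$-element $y\in\bT^F$ induces an outer diagonal automorphism of $K$.

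If $a$ is even, then $q^a\equiv1\pmod 8$ and we put $y=1$. In both cases a Sylow $2$-subgroup of $K$ is generated by subgroups $U\cong V_4$ or $Q_8$ on which $N_{K\langle y\rangle}(U)$ induces $\Aut(U)$.

Let $H_u\le\bH^F$ be generated by the unipotent elements. Let $K^+\ge K$ be its central factor belonging to the given orbit, and let $S$ be a defect group of $\gamma$. By (L2), $\gamma$ covers the principal block of $K^+$. So $S$ contains a Sylow $2$-subgroup of $K^+$. By Lemma \ref{pair}(i), whose proof makes no use of the hyperfocal subgroup, the fusion system of $\gamma$ contains that of the group $SK^+$.

It remains to find an element of $SK^+$ acting on $K^+$ as $y$ does. Restrict to $H_u$ a character of $\gamma$ in the series of $s$. The number of distinct constituents divides the order of the component group of the centraliser of the image of $s$ in the adjoint group. This order is odd, because $s$ has odd order. So the blocks of $H_u$ under $\gamma$ have stabilisers of odd index. As $\bH^F/H_u$ is abelian, $S$ maps onto its Sylow $2$-subgroup. Thus $y\in SH_u$, and the other factors of $H_u$ centralise $K^+$.
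\end{proof}

\begin{lem}\label{exceptional}
Let $\bM$ be an $F$-stable Levi subgroup of $\tilde\bG$ such that $\bK=[\bM,\bM]$ is simple and exceptional. Let $\gamma$ be an isolated block of $\bM^F$ with label $s$ and defect group $S$, and put $\bar S=S/O_2(Z(\bM)^F)$. Then one of the following holds.

\noindent{\bf (i)} The group $\fq(\gamma)$ is non-abelian modulo $Z(\bK)$.

\noindent{\bf (ii)} The element $s$ is central and $\bar S=1$.

\noindent{\bf (iii)} The element $s$ is central, $\bK=E_7$, and $\bar S$ has a cyclic subgroup of index at most $2$.
\end{lem}

\begin{proof}
We use induction on the rank of $\bK$. Let $\Phi_s$ be the set of roots dual to the roots of $C_{\bM^*}(s)$. For non-central $s$, its type is given in the middle column below. The last column lists the root systems of centralisers of involutions in the adjoint group.
\[
\begin{array}{c|c|c}
\bK&\Phi_s&\Phi_t\\ \hline
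G_2&A_2&A_1A_1\\
F_4&A_2A_2&B_4,\ C_3A_1\\
E_6&A_2^3&A_5A_1,\ D_5\\
E_7&A_5A_2&D_6A_1,\ A_7,\ E_6\\
E_8&A_8,\ A_4A_4,\ E_6A_2&D_8,\ E_7A_1
\end{array}
\]
If $s$ is non-central, its centraliser has a component of type $A$. By (L2), the unipotent characters of the corresponding adjoint group have positive defect. The Jordan decomposition of degrees then gives $\bar S\ne1$. So we may assume that $\bar S\ne1$.

Choose $t\in S$ mapping to an involution in $Z(\bar S)$. As $[t,S]\le O_2(Z(\bK))$, we have $|S:C_S(t)|\le2$. Replace $t$ by a fully centralised conjugate; this bound persists. The group $\bC=C_\bM(t)$ is connected, with root system $\Phi_t$ as in the table. In each case $Z(\bC)/Z^\circ(\bC)$ is a $2$-group.

The block $\gamma_t$ of $\bC^F$ in the Brauer pair at $t$ has defect group $C_S(t)$, and $\fq(\gamma_t)\le\fq(\gamma)$. By \cite[Theorem 3.2]{BM}, its label has a centraliser with root system dual to $\Psi=\Phi_s\cap\Phi_t$, for a suitable choice of torus. Let $\bM'\le\bC$ be the Levi subgroup given by (L1).

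The roots take the values $\pm1$ on $t$, so every subsystem $A_2$ meets $\Phi_t$. Hence $\Psi\ne\emptyset$. If $\bK=E_7$, then $\Phi_s$ contains $A_5$, and so $\Psi$ has a component of rank at least $2$. The centre of $\bK$ has odd order in the other types. Thus Lemma \ref{classical} gives (i), except possibly in the following two cases.

\emph{Case $\bK=E_7$, $\Phi_t=E_6$ and $\bM'=\bC$.} Apply induction to $\gamma_t$. If $\fq(\gamma_t)$ is non-abelian, then (i) holds, since $[\bC,\bC]\cap Z(\bK)=1$. Otherwise $\Psi=E_6$, which forces $s$ to be central, and $C_S(t)\le Z(\bC)$. As $Z(\bC)/Z(\bM)$ is a torus of dimension one, (iii) holds.

\emph{Case $\bK=E_8$, $\Phi_t=E_7A_1$ and $[\bM',\bM']$ of type $E_6$ or $E_7$.} Here $\Psi$ is $E_6$, $E_7$, $A_2^3$ or $A_5A_2$. If $\Psi$ contained $E_6$, then $\Phi_s$ would be $E_8$ or $E_6A_2$, and $\Psi$ would also have a component of type $A$. So the label is non-central in $\bM'^*$. Since $\bM'$ is a Levi subgroup of $\tilde\bG$, induction gives (i).
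\end{proof}

Put $L_0=\bG^F$, and let $L^+/L_0$ be the odd part of the abelian group $\tilde\bG^F/L_0$.

\begin{prop}\label{class}
Let $b$ be quasi-primitive and let $L$ be a component of $G$. Then one of the following holds.

\noindent{\bf (i)} The block $d$ is nilpotent.

\noindent{\bf (ii)} The group $L$ is a central quotient of some $L_0$ with $\bG$ of type $A_n$ $(n\ge2)$ or $E_6$, and the blocks of $L^+$ over $d$ are nilpotent.

\noindent{\bf (iii)} We have $L=\SL_2(2^a)$ with $a\ge3$, and $d$ is principal.

\noindent{\bf (iv)} The group $P_L=Q_L$ is elementary abelian of order $8$, and either $L=Co_3$, or $L$ is $J_1$ or ${}^2G_2(q)$ and $d$ is principal.

\noindent{\bf (v)} We have $Q_L\cong V_4$, and automorphisms of $L$ of odd order centralise $O_2(Z(L))$. Either $\Out(L)$ is a $2$-group, or both of the following hold:
\begin{itemize}
\item[(a)] some automorphism with class in $O_2(\Out(L))$ stabilises $(Q_L,f_{Q_L})$ and acts on $Q_L$ as a transposition;
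\item[(b)] $P_L=Q_L$, or $\Out(L)/O_2(\Out(L))$ is cyclic of odd order.
\end{itemize}
In cases {\rm (iii)--(v)} we have $Q_L\le Q$.
\end{prop}

\begin{proof}
Assume that $d$ is not nilpotent. We go through the finite simple groups.

\smallskip\emph{Odd characteristic.} Let $L=L_0/Z_1$. Let $\tilde d$ be a block of $\tilde\bG^F$ over $d$, and let $\gamma$ be the isolated block of a Levi subgroup $\bM^F$ given by (L1). Full subgroups remain full modulo $Z_1$. By Lemma \ref{full}, the image of $\fq(\gamma)$ in $L$ is abelian and lies in $Q\cap Q_L$.

Outside types $A_n$ $(n\ge2)$ and $E_6$, the index of $L_0Z(\tilde\bG^F)$ in $\tilde\bG^F$ is a power of $2$. In those cases $Q_L$ is the image of the hyperfocal subgroup of $\gamma$.

If $\gamma$ is nilpotent, then so are $\tilde d$ and the blocks of $L^+$ under it. The other blocks of $L^+$ over $d$ are twists of these by linear characters, so (ii) holds. Assume that $\gamma$ is not nilpotent. In particular, $\bM$ is not a torus.

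Suppose that $\bM$ has a classical component. By Lemma \ref{classical}, each orbit of classical components has type $A_1^a$ with $q^a\equiv\pm3\pmod8$, and gives an involution $\prod\alpha_i^\vee(-1)\in Z_1$. So $a$ is odd and $Z(\bG)$ has even order. There is no exceptional component, since $E_6$ is a maximal Levi subsystem of $E_7$.

Two orbits would give two central involutions supported on disjoint sets of simple coroots. This needs type $D_n$ with $n$ even, where the three supports are
\[
\{n-1,n\},\qquad\{1,3,\dots,n-3,n-1\},\qquad\{1,3,\dots,n-3,n\}.
\]
These meet pairwise, so there is just one orbit. For $n=4$ they all have even size, so type $D_4$ does not occur. Thus $[\bM,\bM]^F=\SL_2(q^a)$, and the hyperfocal subgroup of $\gamma$ is $\fq(\gamma)\cong Q_8$. Its image in $L$ is $V_4$.

Outside type $A$ this image is $Q_L$. In type $A_{n-1}$ we have $n=2a$, and $\SL_2(q^a)$ has the odd index $(q^a\mp1)/(q\mp1)$ in $(\bM\cap\bG)^F$. So in that type the image is $P_L=Q_L$.

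Suppose next that $\bM$ has no classical component. Then Lemma \ref{exceptional}(iii) holds, and $\bG$ is $E_7$ or $E_8$. As in the proof of Lemma \ref{classical}, $S$ maps onto $\bM^F/Z(\bM)^F\bK^F$, which has order $2$. So the hyperfocal subgroup has a proper image in $\bar S$.

The only subgroups of $\bar S$ with a non-trivial automorphism of odd order are $V_4$ and $Q_8$. Let $\bar U$ be a fully normalised subgroup on which such an automorphism $x$ is realised by fusion. By the extension axiom $\bar U$ is self-centralising, and it is proper in $\bar S$. So the fusion system induces $\Out(\bar U)=S_3$. Let $\hat U$ be the preimage of $\bar U$ in $S$, and lift $x$ to an automorphism of $\hat U$ of order $3$. Then $[\hat U,x]$ is $V_4$ or $Q_8$, and it is full.

Hence the hyperfocal subgroup of $\gamma$ is again $\fq(\gamma)$, and $Q_L$ is abelian. It has no non-trivial fixed points under fusion, so it embeds in $\bar S$. Therefore $Q_L\cong V_4$.

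In both situations $Q_L$ is full for the block of $\tilde\bG^F/Z_1$. As in Lemma \ref{full}, a $2$-element of that group gives (a). Outside type $A$, we have seen that $\bG$ has type $B$, $C$, $D_n$ $(n\ge5)$, $E_7$ or $E_8$, and this gives (b). In all cases $|O_2(Z(L))|\le2$. So (v) holds.

\smallskip\emph{Ree groups.} By the character table \cite{Wd}, the characters in any non-principal block of ${}^2G_2(q)$ have a common degree. Such a block is nilpotent \cite{OT}. So (iv) holds, and $Q_L\le Q$ by Lemma \ref{pair}(i).

\smallskip\emph{Alternating, sporadic and Tits groups, and the exceptional covers of $U_4(3)$, $O_7(3)$ and $G_2(3)$.} Here $\Out(L)$ is a $2$-group, so $Q_L\le Q$ by Lemma \ref{pair}. Thus $Q_L$ is abelian and meets $Z(L)$ trivially. We may therefore factor out $O_2(Z(L))$.

A block of weight $w$ of a symmetric group has the fusion system of $S_{2w}$. For $w\ge3$, its hyperfocal subgroup is a Sylow subgroup of $A_{2w}$ and is non-abelian. This settles the alternating groups, except for $3.A_6$ and $3.A_7$, whose Sylow $2$-subgroups have order $8$. It also excludes $Ly$, where every involution has centraliser $2.A_{11}$, with blocks of weights $4$ and $5$.

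In the remaining groups, a principal block has $Q_L=P_L$, so $L=J_1$ by \cite{Wa}. By the known block distributions \cite{La,GAP}, a non-principal block has defect at most $3$, or has a semidihedral defect group, or has maximal defect in a cover with $Z(L)\ne1$.

In the last case, $L/Z(L)$ has a $2$-local subgroup as follows \cite{At}.
\[
\begin{array}{c|c||c|c}
M_{22},\ U_4(3)&2^4{:}A_6&Fi_{22}&2^{10}{:}M_{22}\\
McL&2^4{:}A_7&Fi_{24}'&2^{11}.M_{24}\\
J_3&2^{1+4}{:}A_5&O_7(3)&2^6{:}A_7\\
Suz&2^{1+6}.U_4(2)&G_2(3)&2^3.L_3(2)\\
O'N&4^3.L_3(2)&&
\end{array}
\]
Its largest normal $2$-subgroup $U$ has $C_L(U)=Z(U)\times Z(L)$. So $N_L(U)$ stabilises $f_U$, and $\Aut_{\cF_L}(U)$ is not solvable. This is a contradiction.

In the other cases, either $Q_L\cong V_4$, or $Q_L=P_L$ is elementary abelian of order $8$. The first possibility gives (v). In the second, $l(d)\in\{5,7\}$ by \cite{KKL}. By \cite[Theorem 6.1]{EKKS}, a block of a quasi-simple group with abelian defect groups belongs to a group named in (iii) or (iv), or has at most three simple modules, or is covered by a nilpotent block. Lemma \ref{pair} excludes the last alternative. So $L$ is $J_1$ or $Co_3$; both groups have trivial multiplier.

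\smallskip\emph{The remaining groups in characteristic $2$.} Here $P_L$ is a Sylow subgroup of $L$. Let $U\le P_L$ be the largest normal $2$-subgroup of a proper parabolic subgroup. Then $C_{\Aut(L)}(U)$ is a $2$-group \cite[2.6.5, 3.1.4]{GLS}, and $C_L(U)=Z(U)\times O_{2'}(Z(L))$. By Lemma \ref{pair}(ii) and the theorems of Alperin and Borel--Tits, $\cF$ contains the fusion system of the group $L$. Thus $P_L\le Q$ is abelian, and (iii) holds.
\end{proof}

\section{Equivariant equivalences for the block $d$}

All $\cO$-algebras below are free of finite rank. A \emph{tilting datum} for $(A,A')$ is a tilting complex $T$ of left $A$-modules together with an isomorphism $A'^{\rm op}\cong\End(T)$ in the homotopy category. We write the latter as a right action. It gives a derived equivalence \cite{Ri89}.

Suppose that $\sigma$ acts on both $A$ and $A'$. A \emph{lift} of $\sigma$ is a $\sigma$-semilinear automorphism $t$ of $T$, in the homotopy category, such that $t(xa')=t(x)\sigma(a')$. The lifts of the identity form the group $Z(A')^\times$. If $\sigma$ is inner on both algebras, it has a lift. For a two-sided tilting complex, lifts are taken in the derived category of bimodules; they give lifts for the underlying datum. Data and lifts can be transported along Morita equivalences.

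The next lemma is a version of Marcus's criterion \cite{M96}.

\begin{lem}\label{cliff}
Let $\hat A$ and $\hat A'$ be crossed products of $A$ and $A'$ with a finite group $\bar H$. Let a group $H$ map to the homogeneous units of both, inducing the same surjection onto $\bar H$. Suppose that $H$ acts on $T$ by lifts $t_h$, with $t_h(x)=hxh^{-1}$ whenever $h$ has degree $1$. Then $\hat A\otimes_AT$ is a tilting datum for $(\hat A,\hat A')$, where $(a\otimes x)h=ah\otimes t_h^{-1}(x)$.
\end{lem}

\begin{proof}
The complex generates the perfect complexes. By adjunction,
\[
\Hom_{\hat A}(\hat A\otimes T,\hat A\otimes T[n])=\bigoplus_{g\in\bar H}\Hom_A(T,\hat A_g\otimes T[n]),
\]
and the lifts give $\hat A_g\otimes T\cong T$. So this group vanishes for $n\ne0$. The stated formula defines a graded homomorphism $\hat A'^{\rm op}\to\End(\hat A\otimes T)$. It is bijective in degree $1$, and hence bijective.
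\end{proof}

Let $d$ be as in Proposition \ref{class}(iii)--(v). Put
\[
f=f_{Q_L},\qquad L'=N_L(Q_L,f),\qquad A=\cO Ld,\qquad A'=\cO L'f .
\]
Let $\Gamma$ be the stabiliser of $(Q_L,f)$ in $\Aut(L)$. Its quotient $\bar\Gamma$ by the image of $L'$ is the stabiliser of $d$ in $\Out(L)$.

For $\sigma\in\Gamma$, let $\cC_\sigma$ be the set of elements of $A\sigma\subseteq\cO[L\rtimes\Gamma]$ commuting with $L$. Define $\cC'_\sigma\subseteq A'\sigma$ similarly. The quotient of $\cC_\sigma$ by its non-units is $k$ if $\sigma$ is inner on $A$, and is $0$ otherwise.

Let $T$ be a tilting datum for $(A,A')$. A lift $t$ of $\sigma$ gives a bijection
\[
\varphi_t:\cC_\sigma\to\cC'_\sigma,\qquad a\sigma\mapsto a'\sigma,\quad\text{where } a\,t(x)=xa'.
\]
These maps are multiplicative and so preserve units. The same is true of the maps $\beta:z\mapsto\Br_{Q_L}(z)f$, which take values in $k\otimes\cC'_\sigma$. We call $d$ \emph{good} if $\Gamma$ acts by lifts $t_\sigma$ on some $T$ in such a way that

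\smallskip
(G1) the automorphism induced by $n\in L'$ acts as $x\mapsto nxn^{-1}$;

(G2) $\varphi_{t_\sigma}$ and $\beta$ agree modulo non-units, for all $\sigma\in\Gamma$.
\smallskip

\noindent Let $\bar\Gamma_0\le\bar\Gamma$ consist of the classes that are inner on $A$.

\begin{lem}\label{crit}
Suppose that $zx=xz$ on $T$ for all $z\in Z(L)$, and that every element of $\Gamma$ has a lift. Suppose that the preimage of a Sylow $2$-subgroup of $\bar\Gamma$ acts by lifts satisfying {\rm (G1)}. Suppose also that the Sylow subgroups of $\bar\Gamma/\bar\Gamma_0$ for odd primes are cyclic. Then $d$ is good.
\end{lem}

\begin{proof}
Take the group of all pairs $(\sigma,t)$, and factor out the normal subgroup of lifts prescribed by (G1). The result is an extension of $\bar\Gamma$ by
\[
Z(A')^\times=k^\times\times(1+J(Z(A'))).
\]
The second factor is uniquely divisible by odd integers. So its component of the extension class is detected on a Sylow $2$-subgroup, and vanishes. We obtain a subgroup $\mathcal G$ which is a central extension of $\bar\Gamma$ by $k^\times$.

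Let $t$ lie over $\bar\Gamma_0$. Modulo non-units we have $\varphi_t=s(t)\beta$ with $s(t)\in k^\times$. The map $s$ is a homomorphism and is invariant under conjugation. It is trivial on the lifts in (G1) and is the identity on $k^\times$. So $\ker s$ is normal in $\mathcal G$, and $\mathcal G/\ker s$ is a central extension of $\bar\Gamma/\bar\Gamma_0$ by $k^\times$. This extension splits over every Sylow subgroup, and hence splits. The preimage of a complement gives the required action.
\end{proof}

We now deal with the Sylow $2$-subgroup. Let $q=2^a\ge4$, let $V$ be the additive group of $\mathbb F_q$, and put $\Lambda=\cO[V\rtimes\mathbb F_q^\times]$. This algebra has $q-1$ linear characters $\lambda$ and one further irreducible character $\infty$, of degree $q-1$. The indecomposable projective modules have characters $\lambda+\infty$. The class sums show that $Z(\Lambda)$ consists of the tuples $(z_\chi)$ over $\cO$ with $z_\lambda\equiv z_\infty\pmod q$ for all $\lambda$. Thus
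\[
Z(\Lambda)^\times=\cO^\times\times\cU,\qquad\cU=\prod_\lambda(1+q\cO).
\]
As $q\ge4$, the logarithm identifies $\cU$ with the permutation $\cO$-module on the $\lambda$.

Let a finite $2$-group $R$ act on $\Lambda$ through field automorphisms, and also act on an $\cO$-algebra $D$. Let $X$ be a two-sided tilting complex for $(D,\Lambda)$ to which every element of $R$ lifts. Assume that the simple $\cK D$-modules have odd dimension. Write
\[
H^*(\cK X)=\bigoplus_\chi V_\chi\otimes W_\chi^*,
\]
where $W_\chi$ affords $\chi$ and each summand lies in a single degree. Since the dimensions are odd, the stabiliser $R_\chi$ has unique representations of determinant $1$ on $V_\chi$ and on $W_\chi$ that are compatible with its action on the algebras.

A lift $t$ of $r\in R_\chi$ acts on $V_\chi\otimes W_\chi^*$ as a scalar $u_\chi(t)$ times the resulting action of $r$. This scalar lies in $\cO^\times$, because a power of $t$ is a central unit. Call $t$ \emph{normalised} if $u_\infty(t)=1$. The normalised lifts form an extension of $R$ by $\cU$. We call a splitting of it a \emph{normalised action}.

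Since $H^1(R,\cU)=0$, any two normalised actions are conjugate under $\cU$. Since $\cU$ is torsion-free, an element acting trivially on both algebras acts trivially in a normalised action.

\begin{prop}\label{det}
For $r\in R$, let $n(r)$ be the number of $r$-fixed linear characters of $\Lambda$. Consider the matrix $(\rk_\cO jDj')$, where $j$ and $j'$ run over the $r$-fixed idempotents of $D$. Suppose that, for every $r$, this matrix has rank at least $n(r)-1$ modulo $2$. Then a normalised action exists.
\end{prop}

\begin{proof}
Let $\mu\le\cO^\times$ be the group of roots of unity of $2$-power order. It embeds in $(\cO/q\cO)^\times$. For a normalised lift $t$ of $r\in R_\lambda$, the residue of $u_\lambda(t)$ modulo $q$ depends only on $r$. This defines a homomorphism $\bar u_\lambda:R_\lambda\to(\cO/q\cO)^\times$.

By Shapiro's lemma, the extension splits if each $\bar u_\lambda$ lifts to a homomorphism $R_\lambda\to\cO^\times$. It therefore suffices to show that $\bar u_\lambda(r)\in\mu$ whenever $r$ fixes $\lambda$. We argue by induction on the order of $r$.

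Let $\psi(v)=(-1)^{\mathrm{Tr}(v)}$, a non-trivial $r$-fixed character of $V$. For a projective $\Lambda$-module $\Pi$, let $\Pi_\psi$ and $\Pi_1$ be obtained by tensoring over $\cO V$ with $\psi$ and with the trivial character. We claim that every $r$-semilinear automorphism $y$ of $\Pi$ satisfies
\begin{equation}\label{cong}
\det(y\mid\Pi_\psi)\equiv\det(y\mid\Pi_1)\pmod q .
\end{equation}
Indeed, $\Pi\cong\cO V\otimes_\cO\Pi_1$, with $\mathbb F_q^\times$ acting diagonally. The semilinear automorphism $y_0=r\otimes(y\mid\Pi_1)$ has the same determinant on $\Pi_\psi$ and on $\Pi_1$. The map $y_0^{-1}y$ is $\Lambda$-linear, so its determinant over $\cO V$ is fixed by $\mathbb F_q^\times$. This determinant thus lies in $\cO+\cO\sum_{v\in V}v$, where $\psi$ and the trivial character agree modulo $q$. The claim follows.

Now let $j\in D$ be an $r$-fixed idempotent and put $Y=\mathbf R\!\Hom_D(X,Dj)$. Let $m_\lambda(j)$ be the coefficient of the projective module $\lambda+\infty$ in the class of $Y$. The action of $r$ on $Dj$ and a normalised lift $t$ give an $r$-semilinear automorphism $y$ of $Y$. On a minimal complex of projective modules, $y$ is bijective in every degree. So \eqref{cong} holds for the alternating products of determinants. We compute these products on the cohomology over $\cK$.

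Only the character $\infty$ contributes to $Y_\psi$. As $t$ is normalised, $y$ has $2$-power order on $H^*(\cK Y_\psi)$. So the left side lies in $\mu$. On $Y_1$, an $r$-orbit of linear characters of length $h$, with representative $\lambda$, contributes $u_\lambda(t^h)^{-m_\lambda(j)}$ times an element of $\mu$. By induction, the orbits with $h>1$ contribute elements of $\mu$ modulo $q$. Therefore
\begin{equation}\label{rel}
\prod_{r\lambda=\lambda}\bar u_\lambda(r)^{m_\lambda(j)}\in\mu .
\end{equation}
The $\bar u_\lambda(r)$ have $2$-power order. So it remains to show that the vectors $m(j)=(m_\lambda(j))_{r\lambda=\lambda}$ span $\mathbb F_2^{\,n(r)}$.

The derived equivalence preserves the Cartan form, and the non-trivial orbits of $r$ have even length. Hence
\[
\rk_\cO jDj'\equiv\sum_\lambda m_\lambda(j)m_\lambda(j')+\sum_\lambda m_\lambda(j)\sum_\lambda m_\lambda(j')\pmod2,
\]
where the sums run over the fixed $\lambda$. As $n(r)$ is odd, the form on the right has rank $n(r)-1$, and its radical is spanned by $(1,\dots,1)$. By hypothesis, the $m(j)$ span a complement to the radical or the whole space. Finally $m_\lambda(1)=\pm\dim V_\lambda$ is odd, so $m(1)$ spans the radical.
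\end{proof}

We identify $\Lambda$ with the group algebra of a Borel subgroup of $\SL_2(q)$.

\begin{lem}\label{oku}
Let $A$ be the principal block algebra of $\cO\SL_2(q)$, where $q=2^a\ge4$. There is a two-sided tilting complex for $(A,\Lambda)$ to which every field automorphism lifts.
\end{lem}

\begin{proof}
Okuyama \cite{O00} constructs a derived equivalence between $k\otimes A$ and $k\otimes\Lambda$ that lifts the stable equivalence given by restriction. It is a composite of elementary tilts at sets of simple modules invariant under field automorphisms. Published accounts are in \cite{CR} and \cite{HLZ}. In particular, field automorphisms permute the indecomposable summands of its tilting complex over $k\otimes A$.

This complex lifts uniquely to $\cO$, and its endomorphism algebra is $\cO$-free \cite{Ri91}. The resulting stable equivalence between that algebra and $\Lambda$ preserves simple modules. So it comes from a Morita equivalence \cite[Theorem 4.14.10]{L18}. We obtain a two-sided tilting complex $X$ for $(A,\Lambda)$ which is stably isomorphic to the bimodule $A$.

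The twist of $X$ by a field automorphism has the same indecomposable summands over $A$. It is therefore $X\otimes_\Lambda Y$ for an invertible bimodule $Y$. As the bimodule $A$ is invariant, $Y$ is stably isomorphic to $\Lambda$. Hence $Y\cong\Lambda$.
\end{proof}

\begin{prop}\label{good1}
In cases {\rm (iii)} and {\rm (iv)} of Proposition \ref{class}, the block $d$ is good.
\end{prop}

\begin{proof}
In both cases $Z(L)=1$ and $\bar\Gamma$ is cyclic. We check the other hypotheses of Lemma \ref{crit}.

In (iii) we have $A'=\Lambda$. Take the complex from Lemma \ref{oku}, and let $R$ be the Sylow $2$-subgroup of the group of field automorphisms. The character degrees $1$ and $q\pm1$ of $A$ are odd. Let $r\in R$ have fixed field $\mathbb F_{q_0}$, so that $n(r)=q_0-1$.

Since $A$ is a permutation $\langle r\rangle$-lattice, $\rk jAj'$ is congruent modulo $2$ to the dimension of the Brauer quotient of $jAj'$ at $\langle r\rangle$. The Brauer quotient of $A$ contains the principal block of $k\SL_2(q_0)$, and its idempotents lift to $r$-fixed idempotents of $A$. For $q_0\ge4$, the Cartan matrix of that block has rank $q_0-2$ modulo $2$, by Lemma \ref{oku}. For $q_0=2$ there is nothing to check. So Proposition \ref{det} applies.

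In (iv), $A$ and $A'$ are derived equivalent, as Brou\'e's conjecture holds over $\cO$ for defect groups of order $8$ \cite{E16}. The group $\bar\Gamma$ is trivial unless $L={}^2G_2(q)$. In that case it is generated by a field automorphism of odd order which centralises a Sylow $2$-subgroup. By the Alperin--Dade theorem on isomorphic principal blocks \cite{A76}, this automorphism is inner on $A$. Applying $\beta$ shows that it is inner on $A'$. So it has a lift.
\end{proof}

For case (v) we need three more results.

\medskip\noindent{\bf (H1)} \emph{Let $B$ be a source algebra with defect group $S$, and let $S_0\trianglelefteq S$ contain the hyperfocal subgroup. There is an $S$-stable unitary subalgebra $B_0$ with $B_0\cap S=S_0$ and $B=B_0\otimes_{S_0}S$. It is unique up to conjugation by $(B^S)^\times$} \cite[Theorem 1.8]{P00}; see also \cite[\S1]{CT}. For the smallest $S_0$ this is the hyperfocal subalgebra.

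\smallskip\noindent{\bf (H2)} \emph{If the hyperfocal subgroup is $V_4$, the hyperfocal subalgebra is Morita equivalent to $\cO A_4$ or to the principal block of $\cO A_5$. Its irreducible characters have odd degree} \cite[Theorem 1.2, Proposition 1.4]{HZZ}.

\smallskip\noindent{\bf (H3)} \emph{The Picard groups of these two algebras are $S_3$ and $\mathbb Z_2$ respectively, and they act faithfully on the three simple modules} \cite[Theorem 1.5]{BKL}.

\begin{prop}\label{good2}
In case {\rm (v)} of Proposition \ref{class}, the block $d$ is good.
\end{prop}

\begin{proof}
\emph{Step 1: a $2$-extension of $L$.} Let $\Gamma_2\le\Aut(L)$ be the preimage of a Sylow $2$-subgroup of $\bar\Gamma$. Let $W$ be a defect group of $d$ in the $\Gamma_2$-algebra $A$. Then $W\Inn(L)=\Gamma_2$. After conjugation, $W$ stabilises $(P_L,f_{P_L})$ and $W\cap\Inn(L)$ is the image of $P_L$. In particular $W\le\Gamma$.

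The idempotents $d$ and $f$ are blocks of $G_1=L\rtimes W$ and $G_1'=L'\rtimes W$. Both have defect group $P_1=P_L\rtimes W$ and hyperfocal subgroup $Q_L$. They have the same fusion system $\cF_1$, since $Q_L$ is normal in it.

By \cite[Proposition 2.3, Lemma 2.4]{HZ}, we have $C_{P_1}(Q_L)=Q_L\times R_0$. Here $R_0$ is the subgroup fixed by the $\cF_1$-automorphisms of odd order, and it is normal in $\cF_1$. The quotient $P_1/R_0$ is $V_4$ or $D_8$. So $P_1=Q_L\rtimes R$ for some $R\ge R_0$ with $|R:R_0|\le2$. The group $C=C_{P_1}(L)$ lies in $R_0$, contains $O_2(Z(L))$, and satisfies $P_1/C\cong W$.

Choose a source idempotent $i\in A^{P_1}$ of the block $d$ of $G_1$, and put $B=i\cO G_1i$. By (H1) with $S_0=P_L$, we can choose its hyperfocal subalgebra $D$ so that
\[
B=D\rtimes R,\qquad iAi=D\rtimes(R\cap P_L).
\]
Define $i'$ and $D'$ in the same way for $G'_1$. The algebras $iAi$ and $i'A'i'$ are Morita equivalent to $A$ and $A'$. What we prove about $D$ in Steps 2 and 3 also applies to $D'$.

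\smallskip\emph{Step 2: there are $R_0$-fixed idempotents $j,j'\in D$ with $\rk jDj'$ odd.} The Brauer quotient $B(R_0)=D(R_0)\rtimes C_R(R_0)$ is Morita equivalent to a block of $kC_{G_1}(R_0)$ with defect group $Q_L\rtimes C_R(R_0)$. Modulo the central subgroup $Z(R_0)$, this becomes a non-nilpotent block with defect group $V_4$ or $D_8$. Such a block has an odd Cartan invariant \cite{Br}.

Its indecomposable projective modules are induced from $D(R_0)$, by Green's theorem. So its Cartan invariants are sums of Cartan invariants of $D(R_0)$, and one of the latter is odd. Lift the corresponding idempotents to $j,j'\in D^{R_0}$. As $jDj'$ is a permutation $R_0$-lattice, its rank has the parity of the dimension of its Brauer quotient.

\smallskip\emph{Step 3: the action of $R$.} Suppose that an automorphism of $D$ acts as a transposition on the simple modules. In both algebras of (H2), the Cartan form is then even on the classes of projective modules fixed by it. By Step 2 and (H3), $R_0$ therefore has trivial image in $\Pic(D)$.

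If $R\ne R_0$, then $B$ has two simple modules, by the case $n=1$ of \cite[Theorem 1.1(ii)]{HZ}. These correspond to the $R$-orbits on the simple $D$-modules. So the elements of $R\setminus R_0$ act as a transposition.

Take $q=4$, so that $\Lambda=\cO A_4$, and let $R/R_0$ act faithfully by field automorphisms. By (H2), (H3) and Lemma \ref{oku}, there is a two-sided tilting complex for $(D,\Lambda)$ to which every element of $R$ lifts. For $r\notin R_0$ we have $n(r)=1$. For $r\in R_0$ we have $n(r)=3$; the Cartan form is alternating modulo $2$, so it has rank $2$ on the $r$-fixed idempotents by Step 2. Thus Proposition \ref{det} gives a normalised action.

Compose this complex with the inverse of the one for $D'$. We get a complex $X$ for $(D,D')$ with an action $r\mapsto t_r$. This action is normalised, in the sense that it is given by the representations of determinant $1$ on the component $\infty$. As before, it is unique up to conjugation by $\cU$, and $C$ acts trivially.

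By Lemma \ref{cliff}, $T_1=iAi\otimes_DX$ is a tilting datum for $(iAi,i'A'i')$. Let $R$ act diagonally on $T_1$, and let $Q_L$ act by conjugation. This is an action of $P_1$ by lifts, in which $P_L$ acts by conjugation and $C$ acts trivially. Transport it to a tilting datum $T$ for $(A,A')$.

Then $zx=xz$ on $T$ for $z\in O_2(Z(L))$. The same holds for the odd part of $Z(L)$, which acts by the same scalars on both sides. Moreover $W$ acts on $T$, and $W\cap\Inn(L)$ acts as in (G1). This gives the action over the Sylow $2$-subgroup required in Lemma \ref{crit}. If $\bar\Gamma$ is a $2$-group, we are done. So assume (a) and (b) of Proposition \ref{class}(v). By (a), $R\ne R_0$.

\smallskip\emph{Step 4: the case $P_L=Q_L$.} Now $iAi=D$. By (a) and Step 3, $O_2(\bar\Gamma)$ acts non-trivially on the three simple $A$-modules. So the image of $\bar\Gamma$ in $S_3$ has order $2$. By (H3), the elements of odd order in $\bar\Gamma$ are inner on $A$, and likewise on $A'$. They therefore lift, and $\bar\Gamma/\bar\Gamma_0$ is a $2$-group. So Lemma \ref{crit} applies.

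\smallskip\emph{Step 5: the remaining case.} Here $\bar\Gamma$ has a normal Sylow $2$-subgroup with cyclic quotient. By a Frattini argument, this quotient is generated by some $\sigma\in\Gamma$ of odd order which normalises $W$ and stabilises the maximal Brauer pairs of $G_1$ and $G_1'$. It suffices to lift $\sigma$. It normalises $R_0$ and acts trivially on $P_1/R_0\cong D_8$, so it normalises $R$.

Compose $\sigma$ with conjugation by a unit of $A^{P_1}$ to get an automorphism $\sigma_1$ fixing $i$. By (H1), there is $w\in(B^{P_1})^\times$ with $w\sigma_1(D)w^{-1}=D$. We claim that $w$ can be taken in $iAi$.

Conjugation by $w$ preserves $iAi$ and fixes $P_1i$, so it preserves the grading of $B$ by $P_1/P_L$. The algebra $B^{P_1}$ is local, with Brauer quotient $kZ(P_1)$. Hence, for some $z\in Z(P_1)$, the component $w_z$ of $w$ in degree $zP_L$ is a $P_1$-fixed unit. As this degree is central, $w_z$ and $w$ induce the same automorphism of $B$. Replacing $w$ by $w_zz^{-1}$ proves the claim.

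We may thus assume that $\sigma_1(D)=D$. Replace $\sigma_1$ by $\sigma_1^{2^n}$, where $n\ge1$ and $2^n\equiv1$ modulo the order of $\sigma$. It still differs from $\sigma$ by conjugation with a unit of $A^{P_1}$. It now induces an even permutation of the simple $D$-modules. This permutation normalises the transposition induced by $R$, so it is trivial. By (H3), $\sigma_1$ is inner on $D$. Construct $\sigma_1'$ on $A'$ in the same way.

The pair $(\sigma_1,\sigma_1')$ has a lift $\tau$ to $X$. The map $r\mapsto\tau t_{\sigma^{-1}(r)}\tau^{-1}$ is again a normalised action. After multiplying $\tau$ by an element of $\cU$, we therefore have $\tau t_r\tau^{-1}=t_{\sigma(r)}$ for all $r\in R$. Then $\sigma_1\otimes\tau$ lifts $(\sigma_1,\sigma_1')$ to $T_1$. So $\sigma$ lifts to $T$, and Lemma \ref{crit} applies.
\end{proof}

\section{Proof of Theorem \ref{MT}}

Let $\nu(G)$ be the product of the orders of the non-abelian composition factors of $G$. This number does not increase on passing to a subgroup. In the next two lemmas, $b$ is quasi-primitive and $L=L_1,\dots,L_t$ is a $G$-orbit of components. We put $N=L_1\cdots L_t$, and $b_N$ is the block of $N$ under $b$.

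\begin{lem}\label{heis}
In case {\rm (ii)} of Proposition \ref{class}, the block $b$ is basically Morita equivalent to a block of a group $G^*$ with $\nu(G^*)<\nu(G)$.
\end{lem}

\begin{proof}
The group $\Aut(L_0)$ is the quotient by $Z(\tilde\bG^F)$ of the semidirect product of $\tilde\bG^F$ with the field and graph automorphisms \cite[2.5.1]{GLS}. So it acts on $L^+$, and the elements of $L_0$ act by conjugation. Write $N=L_0^t/Z$ and put $N^+=(L^+)^t/Z$. Then $G$ acts on $N^+$ through $\Aut(L_0)\wr S_t$, and $N$ acts by conjugation. The group $C=N^+/N$ is abelian of odd order. All blocks of $N^+$ covering $b_N$ are nilpotent.

Let $M\le\cO^\times$ be cyclic of order $|C|$, and put $\hat C=\Hom(C,M)$. Let $\lambda\in\hat C$ act on $N^+\times M$ by $(x,z)\mapsto(x,\lambda(x)z)$. Define $\hat G$ to be the quotient of
\[
(N^+\times M)\rtimes(\hat C\rtimes G)
\]
which identifies the two copies of $N$. The subgroup $M\times\hat C$ is normal in $\hat G$ and has odd order. Let $\theta$ be its linear character which is the inclusion on $M$ and is trivial on $\hat C$.

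An element of $N^+$ fixes $\theta$ only if it lies in $N$. So the stabiliser of $\theta$ is $(M\times\hat C)\rtimes G$, and the part of its group algebra over $\theta$ is $\cO G$. By Fong--Reynolds, $b$ has the same source algebra as a block $\hat b$ of $\hat G$ covering $b_N$.

The blocks of $N^+$ under $\hat b$ are nilpotent. Applying Fong--Reynolds and (KP) to $N^+$ gives a group $G^*$ with
\[
\nu(G^*)\le\nu(\hat G/N^+)=\nu(G/N)<\nu(G).\qedhere
\]
\end{proof}

\begin{lem}\label{up}
In cases {\rm (iii)--(v)} of Proposition \ref{class}, the block $b$ is derived equivalent to a block of a subgroup $G^*$ with $\nu(G^*)<\nu(G)$ that has the same fusion system and the same local block as $b$.
\end{lem}

\begin{proof}
Let $U=Q_{L_1}\times\dots\times Q_{L_t}$ be the hyperfocal subgroup of $b_N$, and let $(U,f)$ be its Brauer pair. By Proposition \ref{class}, $U\le Q$. Put $H=N_G(U,f)$ and $N'=H\cap N=L_1'\cdots L_t'$. A Frattini argument gives $G=NH$.

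\emph{The equivalence.} By Propositions \ref{good1} and \ref{good2}, $d$ is good. Transport its tilting datum to each $L_i$ and take the tensor product. The group $H$ acts on this product through $\Gamma\wr S_t$, with the usual signs for permuting factors.

Let $Z$ be the kernel of $\hat N=L_1\times\dots\times L_t\to N$. Its odd part acts trivially, and by (G1) its left and right actions agree. The endomorphism complex of the tensor product consists of free $\cO O_2(Z)$-modules. Its only cohomology is $\bigotimes_iA_i'$, which is also free over $\cO O_2(Z)$. So taking $Z$-coinvariants gives a tilting datum $T$ for $(\cO Nb_N,\cO N'f)$.

The group $H$ acts on $T$ by lifts $t_h$, and $N'$ acts by conjugation. By Lemma \ref{cliff}, $\cO Gb_N$ and $\cO Hf$ are derived equivalent.

\emph{The corresponding block.} Write $b=\sum_gb_g$ according to the cosets $g\in G/N$, and choose $h\in H$ in each coset $g$. Define the maps $\varphi_{t_h}$ as in Section 4. The formula in Lemma \ref{cliff} shows that $b$ corresponds to the block $b'=\sum_g\varphi_{t_h}(b_g)$ of $H$. We claim that
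\begin{equation}\label{hk}
b'=\Br_U(b)f\quad\text{in }kH .
\end{equation}
Both sides are central idempotents. They lie in the centraliser of $N'$ in $kHf$, in which the homogeneous non-units span a nilpotent ideal. So it suffices to compare their components modulo non-units.

Suppose that $h$ moves some $L_i$. The block $d$ has at least two irreducible characters trivial on $O_2(Z(L))$, so $h$ moves a character of $b_N$. Thus $h$ is not inner on $\cO Nb_N$, and there are no units in degree $g$ on either side.

Suppose that $h$ normalises every $L_i$. The element $b_g$ is a linear combination of $N$-class sums of elements $x\in Nh$ of odd order. Such an $x$ acts on $\hat N$ with odd order and centralises $O_2(Z(\hat N))$. Hence the class of $x$ is the image of a class in $\hat Nh$, and the fibres have odd size. By coprime action, an element of this class centralises $U$ in $\hat N$ if and only if it does so in $N$. Up to an odd scalar, the class sum is thus the image of a tensor product of class sums for the $L_i$. Both maps can be computed factor by factor, and they agree modulo non-units by (G2). This proves \eqref{hk}.

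\emph{The local block.} Suppose that $(U,e_U)^g\le(P,e_P)$. Then $U^g\le P\cap N$. The block $e_{U^g}$ covers both $f^g$ and the block at $U^g$ in the chosen family of $b_N$-Brauer pairs. After multiplying $g$ by an element of $C_G(U^g)$, we may assume that these two blocks coincide. Since $U=[U,O^2(N')]$, the group $U^g$ then lies in the hyperfocal subgroup of $b_N$. So $U^g=U$.

As $U\le Q$ and $Q$ is normal in $\cF$, it follows that $U$ is normal in $\cF$ and that $N_G(Q,e_Q)\le G^*=N_G(U)$. The block $b^*$ of $G^*$ covering $e_U$ therefore has fusion system $\cF$ and the same local block as $b$. It covers $f$. Its Fong--Reynolds correspondent $b^*f$ is a summand of $\Br_U(b)f$, and so equals $b'$ by \eqref{hk}. Finally, $N_N(U)$ has a proper image in $N/Z(N)$, so $\nu(G^*)<\nu(G)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT}]
Choose a counterexample with $\nu(G)$ minimal and, subject to this, with $|G:O_{2'}(Z(G))|$ minimal. By Lemma \ref{basic} and Fong--Reynolds, $b$ is quasi-primitive.

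Suppose that $b$ covers a nilpotent block of $N\trianglelefteq G$, with defect group $S$. We may assume that $N\ge O_{2'}(Z(G))$. By (KP) and minimality, $|S|\,|G:N|\ge|G:O_{2'}(Z(G))|$. So $N=S\times O_{2'}(Z(G))$. In particular, $O_{2'}(G)$ is central, and no component satisfies Proposition \ref{class}(i).

Case (ii) is excluded by Lemmas \ref{heis} and \ref{basic}. Cases (iii)--(v) are excluded by Lemma \ref{up}. So $G$ has no components.

Put $O=O_2(G)$. Then $C_G(O)=Z(O)\times O_{2'}(Z(G))$ and $\Aut_\cF(O)=G/C_G(O)$. As $Q$ is normal in $\cF$, the subgroup $\Aut_Q(O)$ is normal in $\Aut_\cF(O)$. Thus $QC_G(O)$ is a normal nilpotent subgroup of $G$, and $Q\le O$. Since $Q$ is strongly closed, it is normal in $G$. Hence $b=c$, a contradiction.
\end{proof}

We end with the consequences for characters and for Brou\'e's conjecture. Part (ii) removes the centrality assumptions and the bound on $n$ from \cite[Theorem 1.1]{HZ}.

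\begin{cor}
Let $b$ be a $2$-block with an abelian hyperfocal subgroup $Q$.

\noindent{\bf (i)} The blocks $b$ and $c$ are perfectly isometric and have isomorphic centres. We have $l(b)=l(c)$, and the two blocks have the same number of irreducible characters of each height.

\noindent{\bf (ii)} If $Q=\mathbb Z_{2^n}\times\mathbb Z_{2^n}$ with $n\ge1$, then $k(b)=k(c)$. Moreover $l(b)=3$ if $N_G(P)$ controls $b$, and $l(b)=2$ otherwise.

\noindent{\bf (iii)} If $P$ is abelian, then $b$ is derived equivalent to its Brauer correspondent in $N_G(P)$.
\end{cor}

\begin{proof}
Part (i) lists invariants of derived equivalences over $\cO$; see \cite{B90}.

For (ii), note that the block $e_Q$ of $C_G(Q)$ has one simple module. So $l(c)$ is the number of simple modules of a twisted group algebra of $\Aut_\cF(Q)$. This group is an extension of $E\cong\mathbb Z_3$ by a $2$-group, so the twist is trivial. The number is $3$ if $P$ centralises $\Omega_1(Q)$, and $2$ otherwise. By \cite[Proposition 2.3]{HZ}, the first case is exactly the controlled one.

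For (iii), the group $N_G(Q,e_Q)/C_G(Q)$ has odd order and the block $e_Q$ of $C_G(Q)$ is nilpotent. By \cite{Z16}, the local block is Morita equivalent to its Brauer correspondent. This is the block $e_P$ of $N_G(P,e_P)$, up to Fong--Reynolds correspondence. Now apply Theorem \ref{MT}.
\end{proof}

\end{document}
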